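\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\T}{\mathcal T}
\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{An instance optimal ensemble-adaptive finite element method for nonlinear problems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of partial differential equations often have singularities, and an adaptive finite element method (AFEM) has to find an economical mesh without knowing them. The method is instance optimal if each of its meshes is, up to constants, as accurate as the best mesh of comparable size. For methods that only refine, this property has been known for linear symmetric problems in two dimensions. We construct a method that has it in every dimension and for every polynomial degree. The problem may be nonsymmetric, indefinite, and nonlinear, and it need not have an energy. As in ensemble algorithms for fluid flow, only one shared linear operator is inverted and the fluctuation about it is treated explicitly. We combine this splitting with a marking rule based on accumulated error indicators. The number of linear solves is logarithmic, and their cumulative size grows at the optimal rate. The results cover the three-dimensional Poisson problem, quasilinear equations, least-squares methods with their built-in estimator, the steady Navier-Stokes equations near a reference flow, and Hamilton-Jacobi-Bellman and Isaacs equations with measurable Cordes coefficients.
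\end{abstract}

\section{Introduction}

Adaptive mesh refinement is the usual way to approximate functions with corner, edge, or interface singularities at an acceptable cost. Its theory mostly concerns rates: if the solution can be approximated with error $O(N^{-s})$ using $N$ elements, then the method attains the same $s$. A stronger requirement is \emph{instance optimality}. It asks for constants $C$ and $\Lambda$, independent of the solution, such that each computed mesh $\T_n$ and each competing refinement $\T_*$ of the initial mesh $\T_0$ satisfy
\begin{equation}\label{io}
\#\T_n-\#\T_0\ge\Lambda(\#\T_*-\#\T_0)\quad\Longrightarrow\quad
\text{error on }\T_n\le C\cdot\text{best error on }\T_*.
\end{equation}
Diening, Kreuzer, and Stevenson \cite{DKS} achieved \eqref{io} without coarsening for the Poisson problem in two dimensions. As far as we know, it has remained open whether this can be done in three dimensions, or for nonsymmetric or nonlinear problems. For fully nonlinear equations, even optimal rates have not been available.

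Our starting point comes from a different subject. The ensemble algorithm of Jiang and Layton \cite{JL} advances many flows with one matrix. It treats the operator belonging to the ensemble mean implicitly and the fluctuations explicitly. Gunzburger, Jiang, and Schneier \cite{GJS} showed that this splitting can be carried out in the nested Galerkin spaces supplied by proper orthogonal decomposition.

We carry it out in the nested spaces supplied by mesh refinement, and we use it twice. In the algorithm, the fluctuation stays frozen while the mesh grows, so that one linear solve can certify a long sequence of refinements. In the analysis, the iterates on successive meshes are viewed as an ensemble. When the fluctuation is frozen at their mean, all members become Galerkin approximations of a single linear problem. This replaces the energy arguments of the existing nonlinear theory. The second ingredient is a marking rule in which each element accumulates its share of the estimator and is bisected when the total reaches one.

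The aim of this paper is to prove that the resulting method, \emph{En-AFEM}, satisfies \eqref{io} (Theorem \ref{th:io}), uses a logarithmic number of solves, and has optimal cumulative work (Theorem \ref{th:cost}). For Isaacs equations and least-squares methods, the error in \eqref{io} contains no oscillation term.

\subsection{Previous works on optimal adaptive algorithms}

Optimal rates were obtained with coarsening in \cite{BDD} and without it in \cite{S07,CKNS}. The axiomatic theory \cite{CFPP} rests on stability, discrete reliability, estimator reduction, and quasi-orthogonality. We assume neither of the last two. Feischl \cite{F22} derived a sufficient form of quasi-orthogonality for linear inf-sup stable problems, including Taylor-Hood approximations of the Stokes problem. The nonlinear results require a potential \cite{GHPS} or additional smoothness and structure \cite{FFP}.

The theorem of \cite{DKS} was extended to Crouzeix-Raviart elements in \cite{KS16} and to higher degrees and goal functionals in \cite{IP}. These proofs use an energy and the combinatorics of planar bisection, and they do not bound the cumulative work. Near-best meshes can also be obtained for linear elliptic problems by coarsening repeatedly \cite{BDD,CNSV}.

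For least-squares methods, the built-in estimator is known to give convergence \cite{FP}, whereas optimal rates were proved with other estimators \cite{CP}. For Hamilton-Jacobi-Bellman and Isaacs equations with Cordes coefficients \cite{SS}, adaptive methods were shown to converge, without a rate, in \cite{GS,KS22}.

Several of our tools are borrowed. Iteration with a fixed operator goes back to Zarantonello and Campanato, and comparing its increment with the estimator is standard \cite{GHPS}. Lemma \ref{lm:loc} is a form of Stevenson's comparison argument \cite{S07}. The marking rule extends the modified errors of tree approximation \cite{BD,B18,BFV} to indicators that change with the discrete solution. Its accounting resembles that of primal-dual covering algorithms \cite{BE} and of adaptive sampling \cite{ADK}.

\section{Notation and preliminaries}

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz polytope. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of scalar, vector, or matrix valued $L^2(\Omega)$, and $\|\cdot\|_K$ for the $L^2$ norm on $K$.

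Let $\T_0$ be a conforming simplicial mesh satisfying the matching condition of \cite{S08}, and let $\TT$ be the set of its conforming refinements by newest vertex bisection. Each $\T\in\TT$ is the set of leaves of a finite subforest of one fixed binary forest. Let $I(\T)$ be the set of simplices that were bisected to create $\T$, and put
$$|\T|:=\#I(\T)=\#\T-\#\T_0.$$
We write $\T\le\T'$ if $I(\T)\subset I(\T')$. For $\M\subset\T$, the set $\omega_\T(\M)$ consists of the elements of $\T$ that meet an element of $\M$. We let $h_K=\operatorname{vol}(K)^{1/d}$. Finally, ${\tt refine}(\T,K)$ is the coarsest conforming refinement of $\T$ in which $K$ is bisected. We use the following facts \cite{BDD,S08,CKNS}.
\begin{itemize}
\item The meshes are uniformly shape regular, so that $\#\omega_\T(\{K\})\le C_\omega$.
\item Any two meshes have an overlay $\T\oplus\T_*\in\TT$ with $I(\T\oplus\T_*)=I(\T)\cup I(\T_*)$. In particular, $\T\setminus(\T\oplus\T_*)=\T\cap I(\T_*)$.
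\item If $\T$ results from $\T_0$ by $m$ calls of ${\tt refine}$, then $|\T|\le C_{\rm cl}m$.
\end{itemize}

We state the problem in a form that includes Galerkin, mixed, and least-squares methods. Let $X$ be a real Hilbert space of vector valued functions on $\Omega$. Some components of $w\in X$, collected in $w^\circ$, lie in $H^1_0(\Omega)$ and satisfy $\|\nabla w^\circ\|\le C\|w\|_X$. Let $D:X\to L^2$ be bounded, linear, and local, i.e., $Dw=0$ on any simplex on which $w=0$. Given $f\in L^2$ and Lipschitz maps $g,r:X\to L^2$ of matching sizes, we suppose that $u\in X$ solves
\begin{equation}\label{pde}
-\dv g(u)=f,\qquad r(u)=0.
\end{equation}
Then $\A u=0$, where $\A:X\to X'$ is defined by
$$\langle\A v,w\rangle=(g(v),\nabla w^\circ)-(f,w^\circ)+(r(v),Dw).$$
Either equation in \eqref{pde} may be absent, in which case the corresponding terms are omitted throughout.

\begin{assumption}\label{as1}
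The spaces $X_\T\subset X$ are finite dimensional, and $X_\T\subset X_{\T'}$ if $\T\le\T'$. There are uniformly bounded linear maps $\Pi_\T:X\to X_\T$ such that $z=w-\Pi_\T w$ satisfies
\begin{gather}
\sum_{K\in\T}\big(h_K^{-2}\|z^\circ\|_K^2+h_K^{-1}\|z^\circ\|_{\partial K}^2\big)\le C\|w\|_X^2,\label{sz}\\
z=0\ \text{ on each }K\in\T\setminus\omega_\T(\T\setminus\T')\quad\text{if }w\in X_{\T'},\ \T\le\T'.\label{local}
\end{gather}
\end{assumption}

For Lagrange elements, the Scott-Zhang operator \cite{SZ} has these properties.

\begin{assumption}\label{as2}
There is a splitting $\A=B-\Phi$ into a linear \emph{shared operator} $B:X\to X'$ and a \emph{fluctuation} $\Phi$, and there are constants $0<c_b\le C_b$ and $0\le q<1$, such that $\|B\|\le C_b$,
$$\sup_{0\ne w\in Y}\frac{\langle Bv,w\rangle}{\|w\|_X}\ge c_b\|v\|_X\quad\forall v\in Y,\qquad\text{for }Y=X\text{ and all }Y=X_\T,$$
and $\|\Phi(v)-\Phi(w)\|_{X'}\le qc_b\|v-w\|_X$ for all $v,w\in X$.
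\end{assumption}

For the same spaces $Y$ and for $v,w\in Y$, it follows that
\begin{equation}\label{stab}
(1-q)c_b\|v-w\|_X\le\|\A v-\A w\|_{Y'}\le2C_b\|v-w\|_X.
\end{equation}

\begin{definition}
Let $Q_\T$ be the $L^2$ projection onto discontinuous piecewise polynomials of a fixed degree $k'\ge0$. The \textbf{oscillation} is given by
$$\osc_\T(K)^2=\|g(u)-Q_\T g(u)\|_K^2+h_K^2\|f-Q_\T f\|_K^2,\qquad\osc_\T^2=\sum_{K\in\T}\osc_\T(K)^2.$$
The \textbf{best error} on $\T$ and the best error with $N$ bisections are
$$E(\T)=\min_{v\in X_\T}\|u-v\|_X+\osc_\T,\qquad\sigma_N=\min\{E(\T):\T\in\TT,\ |\T|\le N\}.$$
\end{definition}

Generic constants $C$ depend only on $\T_0$, $k'$, the constants above, the Lipschitz constants of $g$ and $r$, and, when the algorithm is involved, its parameter $\lambda$. They do not depend on $u$, $f$, or the mesh in $\TT$.

\section{The ensemble-adaptive finite element method}

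The method alternates between improving the iterate on a fixed mesh and improving the mesh for a fixed iterate. We describe the two operations and then the rule that chooses between them.

\subsection{The shared-matrix step}

For $F\in X'$, define $S_\T F\in X_\T$ by $\langle BS_\T F,w\rangle=\langle F,w\rangle$ for all $w\in X_\T$. Then $\|S_\T\|\le1/c_b$. The Galerkin projections $G_\T=S_\T B$ satisfy
\begin{equation}\label{proj}
\|G_\T\|\le\Gamma:=C_b/c_b,\qquad G_\T G_{\T'}=G_{\T'}G_\T=G_\T\quad\text{if }\T\le\T'.
\end{equation}
Treating $B$ implicitly and $\Phi$ explicitly sends $v\in X_\T$ to
$$S_\T\Phi(v)=v-S_\T\A v.$$
The matrix of this step does not depend on $v$. We denote the length of the step by $\zeta_\T(v):=\|S_\T\A v\|_X$.

\subsection{Marking by accumulated indicators}

For $v\in X$ and $K\in\T$, put $g_\T=Q_\T g(v)$ and
\begin{equation}\label{eta}
\eta_\T(K,v)^2=h_K^2\|f+\dv g_\T\|_K^2+h_K\|[g_\T\mathbf n]\|_{\partial K\cap\Omega}^2+\|g(v)-g_\T\|_K^2+\|r(v)\|_K^2,
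\end{equation}
where $[g_\T\mathbf n]$ is the normal jump. Let $\eta_\T(\M,v)^2$ be the sum over $K\in\M$, and let $\eta_\T(v)=\eta_\T(\T,v)$. The last two terms in \eqref{eta} carry no power of $h_K$, so refinement need not reduce them. Define the \emph{speeds}
$$\mu_\T(K,v)=\frac{\eta_\T(\omega_\T(\{K\}),v)^2}{\sum_{K'\in\T}\eta_\T(\omega_\T(\{K'\}),v)^2},$$
with $\mu_\T(K,v)=1/\#\T$ if $\eta_\T(v)=0$. The speeds sum to one.

Each element of the current mesh carries a clock, which shows $0$ when the element is created. The procedure ${\tt grow}(\T,v,\Delta)$ lets the clocks run for a total time $\Delta$, the clock of $K$ at speed $\mu_\T(K,v)$. Whenever the clock of a current element $K$ shows $1$, the mesh is replaced by ${\tt refine}(\T,K)$ and the speeds are recomputed with the same $v$. Ties are processed one at a time. The procedure returns the final mesh. \emph{Elements that are not bisected keep their clock readings, also from one call to the next.} No linear system is solved in ${\tt grow}$.

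\subsection{The adaptive loop}

Fix $\lambda>0$. Start from $\T_0$, $u^0=0$, and $\Delta_0=1$, with all clocks at $0$. The method \emph{En-AFEM} is the following: \emph{for $n=0,1,\ldots$, compute $S_{\T_n}\A u^n$, $\zeta_n=\zeta_{\T_n}(u^n)$, and $\eta_n=\eta_{\T_n}(u^n)$. If $\zeta_n\ge\lambda\eta_n$, perform the update step}
$$u^{n+1}=u^n-S_{\T_n}\A u^n,\qquad\T_{n+1}=\T_n,\qquad\Delta_{n+1}=\Delta_n/4.$$
\emph{Otherwise, perform the refinement step}
$$u^{n+1}=u^n,\qquad\T_{n+1}={\tt grow}(\T_n,u^n,\Delta_n),\qquad\Delta_{n+1}=2\Delta_n.$$

We write $\xi_n=\zeta_n+\eta_n$. Let $U(j,n)$ be the number of update steps among $j,\ldots,n-1$, and let $t_n$ be the sum of $\Delta_j$ over the refinement steps $j<n$. Each call of ${\tt refine}$ uses up a full clock, and the speeds sum to one. Hence at most $t_n$ calls precede step $n$. In particular, ${\tt grow}$ terminates. Since also $\Delta_{j+1}-\Delta_j\le t_{j+1}-t_j$, we have
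\begin{equation}\label{count}
|\T_n|\le C_{\rm cl}t_n,\qquad\Delta_n\le1+t_n.
\end{equation}

\section{Stability analysis of En-AFEM}

We show that the error never grows by more than a fixed factor and that it decays geometrically in the number of update steps. The first lemma collects standard properties of the estimator.

\begin{lemma}\label{lm:est}
{\rm[A posteriori estimates]} There is $C_0\ge1$ such that, for $\T\le\T'$, $v\in X_\T$, and $w\in X$,
\begin{gather}
\eta_{\T'}(w)\le C_0\big(\eta_\T(v)+\|v-w\|_X\big),\qquad\zeta_\T(v)\le C_0\zeta_{\T'}(v),\label{mono}\\
\zeta_\T(v)\le C_0\|u-v\|_X,\qquad\|u-v\|_X+\osc_\T\le C_0\big(\zeta_\T(v)+\eta_\T(v)\big).\label{rel}
\end{gather}
\end{lemma}
\begin{proof}
See Appendix \ref{app:est}.
\end{proof}

The next lemma takes the place of an energy. It says that the shared-matrix iteration cannot keep making long steps, however the spaces are enlarged between steps.

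\begin{lemma}\label{lm:ens}
{\rm[Ensembles of iterates on nested meshes]} Let $\T^0\le\T^1\le\cdots$ be any meshes in $\TT$. Let $v_0\in X_{\T^0}$ and $v_{i+1}=S_{\T^i}\Phi(v_i)$. Put $C_1=2\Gamma/(1-q)$ and $R=C_1\|u-v_0\|_X$. Then $\|v_i-v_0\|_X\le R$ for all $i$. Moreover, for every $\delta>0$ there is an integer $M$, depending only on $\delta$, $q$, and $\Gamma$, such that
$$\min_{0\le i<M}\|v_{i+1}-v_i\|_X\le\delta R.$$
\end{lemma}
\begin{proof}
See Appendix \ref{app:ens}.
\end{proof}

\begin{theorem}\label{th:stab}
{\rm[Stability of En-AFEM]} For every $\lambda>0$ there are $C_2\ge1$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{decay}
\xi_n\le C_2\,\kappa^{U(j,n)}\xi_j\qquad\text{for }0\le j\le n.
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:stab}.
\end{proof}

\section{Error analysis of En-AFEM}

Suppose that a competing mesh is much more accurate than the current one and that the step $\zeta_\T(v)$ is short. Then a fixed share of the estimator lies next to elements that the competitor has bisected.

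\begin{lemma}\label{lm:loc}
{\rm[Location of the estimator]} After enlarging $C_0$, we have for all $\T,\T_*\in\TT$ and $v\in X_\T$
\begin{equation}\label{loc}
\eta_\T(v)\le C_0\Big(\zeta_\T(v)+\eta_\T\big(\omega_\T(\T\cap I(\T_*)),v\big)+E(\T_*)\Big).
\end{equation}
\end{lemma}
\begin{proof}
See Appendix \ref{app:est}.
\end{proof}

The constant $C_0$ does not depend on $\lambda$. We set
$$\lambda_*=\frac1{4C_0^3},\qquad\theta=\frac1{4C_0^2C_\omega},\qquad\Lambda=\frac{6C_{\rm cl}}\theta,\qquad C_*=5C_0^2C_2.$$

\begin{theorem}\label{th:io}
{\rm[Instance optimality of En-AFEM]} Let Assumptions \ref{as1} and \ref{as2} hold and let $0<\lambda\le\lambda_*$. Then, for all integers $n\ge0$ and $N\ge1$,
\begin{equation}\label{time}
t_n>5N/\theta\quad\Longrightarrow\quad\xi_n\le C_*\sigma_N.
\end{equation}
In particular,
\begin{equation}\label{main}
\#\T_n-\#\T_0\ge\Lambda N\quad\Longrightarrow\quad\|u-u^n\|_X+\osc_{\T_n}\le C_0C_*\,\sigma_N.
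\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:io}.
\end{proof}

\begin{theorem}\label{th:cost}
{\rm[Complexity of En-AFEM]} Under the same hypotheses, let $0<\varepsilon<\xi_0$ and let $N\ge1$ satisfy $C_*\sigma_N\le\varepsilon$. Then there is a first index $n_\varepsilon$ with $\xi_{n_\varepsilon}\le\varepsilon$, and
\begin{equation}\label{steps}
|\T_{n_\varepsilon}|\le2\Lambda N,\qquad n_\varepsilon\le C\big(1+\log N+\log(\xi_0/\varepsilon)\big).
\end{equation}
If, for some $s>0$, we have $\sigma_m\le A_sm^{-s}$ for all $m\ge1$, then
\begin{equation}\label{work}
\sum_{n=0}^{n_\varepsilon}\#\T_n\le C(s)\Big(\frac{A_s+\xi_0}\varepsilon\Big)^{1/s}.
\end{equation}
\end{theorem}
\begin{proof}
See Appendix \ref{app:cost}.
\end{proof}

\section{Applications}

We first comment on the cost and then verify Assumptions \ref{as1} and \ref{as2} for four classes of problems. Theorems \ref{th:io} and \ref{th:cost} hold for each of them.

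\subsection{Computational costs}

Step $n$ solves one linear system on $\T_n$. The sum in \eqref{work} is the customary measure of work \cite{GHPS}. It presumes that element integrals are available at unit cost and that the shared system is solved in linear time. Within ${\tt grow}$, the normalization of the speeds only changes the time scale, and a bisection changes a bounded number of unnormalized speeds. The clocks can therefore be kept in a heap, at a logarithmic cost per element that \eqref{work} does not count.

An ensemble of $J$ problems with the same $B$ is a single problem on $X^J$ with the mean square norm, and its constants do not depend on $J$. Each step then solves one system with $J$ right-hand sides, and the mesh is instance optimal among all meshes common to the ensemble.

\subsection{Example 1: Poisson and quasilinear problems}

Consider $-\dv a(x,\nabla u)=f$ in $X=H^1_0(\Omega)$, normed by $\|\nabla\cdot\|$, in any dimension. Let $a$ be measurable in $x$, with $a(\cdot,0)\in L^2$ and, for constants $0<c_a\le C_a$,
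$$(a(x,y)-a(x,z))\cdot(y-z)\ge c_a|y-z|^2,\qquad|a(x,y)-a(x,z)|\le C_a|y-z|.$$
Use Lagrange elements of any degree $k\ge1$, and take $k'=k-1$, $g(v)=a(\cdot,\nabla v)$, and $\langle Bv,w\rangle=(C_a^2/c_a)(\nabla v,\nabla w)$. Expanding the square shows that Assumption \ref{as2} holds with $c_b=C_b=C_a^2/c_a$ and $q^2=1-c_a^2/C_a^2$. Neither a potential nor a derivative of $a$ is needed.

For the Poisson problem, \eqref{eta} is the classical residual indicator, and an update step produces the Galerkin solution. Moreover, $\|\nabla u-Q_\T\nabla u\|\le\min_{v\in X_\T}\|\nabla(u-v)\|$. Thus $E(\T)$ is equivalent to the usual total error, and \eqref{main} is the optimality property of \cite{DKS}, now in every dimension.

\subsection{Example 2: Hamilton-Jacobi-Bellman and Isaacs equations}

Let $\Omega$ be convex and $d\in\{2,3\}$. Consider
\begin{equation}\label{isaacs}
\inf_\alpha\sup_\beta\big(A^{\alpha\beta}:\nabla^2y-f^{\alpha\beta}\big)=0\ \text{ in }\Omega,\qquad y=0\ \text{ on }\partial\Omega.
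\end{equation}
The control sets are countable; compact metric control sets with continuous dependence on the controls reduce to this case. The data are measurable, and $\sup_{\alpha,\beta}|f^{\alpha\beta}|\in L^2$. The matrices are symmetric, uniformly bounded, and uniformly positive definite. We assume the Cordes condition
$$(\tr A^{\alpha\beta})^2\ge(d-q^2)|A^{\alpha\beta}|^2\qquad\text{for some }0\le q<1,$$
where $|\cdot|$ is the Frobenius norm. For $d=2$ it follows from uniform ellipticity.

With $\gamma^{\alpha\beta}=\tr A^{\alpha\beta}/|A^{\alpha\beta}|^2$, the condition reads $|\gamma^{\alpha\beta}A^{\alpha\beta}-{\rm Id}|\le q$. The rescaled linear operators thus form an ensemble that fluctuates about the Laplacian. As in \cite{SS,KS22}, put
$$F(x,Z)=\inf_\alpha\sup_\beta\gamma^{\alpha\beta}(A^{\alpha\beta}:Z-f^{\alpha\beta}).$$
The weights lie between two positive constants, so \eqref{isaacs} is equivalent to $F(\cdot,\nabla^2y)=0$. For all square matrices $Z,Z'$,
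\begin{equation}\label{cordes}
|F(x,Z)-F(x,Z')-\tr(Z-Z')|\le q|Z-Z'|.
\end{equation}

Following \cite{GS}, we approximate $u=\nabla y$. Let $X$ consist of the fields in $H^1(\Omega)^d$ with zero tangential trace. Put $Dw=(\dv w,\rot w)$ and $\|w\|_X=\|Dw\|$. On convex polytopes, $\|\nabla w\|\le\|Dw\|$ for all $w\in X$ \cite{CD,GS}, and $\|\cdot\|_X$ is equivalent to the $H^1$ norm. By \eqref{cordes}, the map $y\mapsto\Delta^{-1}(\Delta y-F(\cdot,\nabla^2y))$ is a contraction of $H^2\cap H^1_0$ in the norm $\|\Delta y\|$. Hence \eqref{isaacs} has a unique strong solution. Omit $g$ and $f$, and set
$$r(v)=(F(\cdot,\nabla v),\rot v),\qquad\langle Bv,w\rangle=(Dv,Dw).$$
Then $r(u)=0$, and \eqref{cordes} gives Assumption \ref{as2} with $c_b=C_b=1$. Let $X_\T$ consist of the fields in $X$ that are piecewise polynomials of degree $k\ge1$.

\begin{lemma}
These spaces satisfy Assumption \ref{as1}, and their union is dense in $X$.
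\end{lemma}
\begin{proof}
Apply the Scott-Zhang operator to all components, averaging over a boundary face at each boundary node. The value at such a node is then normal to the chosen face. Reset the value to zero at every node $z$ that lies on two or more facets of $\Omega$. The result $\Pi_\T w$ belongs to $X_\T$. Two facets that meet have linearly independent normals, so continuous fields in $X$ vanish at these nodes. Hence \eqref{local} holds.

Let $a_1$ be the value removed at $z$. Let $a_2$ be the value obtained from a mesh face that contains $z$ and lies in another facet. The two are multiples of independent normals, so $|a_1|\le C|a_1-a_2|$. Both averages reproduce constants. The trace and Poincar\'e inequalities on the union $\Omega_z$ of the elements containing $z$, whose diameter we call $h_z$, therefore give
$$|a_1|\le Ch_z^{1-d/2}\|\nabla w\|_{\Omega_z}.$$
The gradient of the whole correction is thus bounded in $L^2$ by $C\|\nabla w\|_{\bigcup_z\Omega_z}$. This proves uniform boundedness. Under uniform refinement the correction tends to zero and the Scott-Zhang interpolants converge in $H^1$, which proves density.
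\end{proof}

Here $\eta_\T(K,v)=\|r(v)\|_K$ and there is no oscillation. Theorem \ref{th:io} reads
$$\#\T_n-\#\T_0\ge\Lambda N\quad\Longrightarrow\quad\|\nabla y-u^n\|_{H^1}\le C\min_{|\T|\le N}\ \min_{v\in X_\T}\|\nabla y-v\|_{H^1}.$$
No continuity of the coefficients in $x$ and no regularity beyond $y\in H^2$ is used.

\subsection{Example 3: Least-squares methods}

Let $d\in\{2,3\}$. Suppose that $-\dv(A\nabla y)+c\cdot\nabla y+c_0y=\varphi$ is uniquely solvable in $H^1_0$ for each $\varphi\in L^2$. The coefficients are bounded and measurable, and $A$ is symmetric and uniformly positive definite. On $X=H^1_0\times H(\dv)$, define
$$D(y,\tau)=(\tau-A\nabla y,\ -\dv\tau+c\cdot\nabla y+c_0y),\qquad r(v)=Dv-(0,\varphi),$$
and omit $g$ and $f$. The norm $\|D\cdot\|$ is equivalent to that of $X$ \cite{CLMM}. Thus $\langle Bv,w\rangle=(Dv,Dw)$ satisfies Assumption \ref{as2} with $q=0$.

Use Lagrange and Raviart-Thomas elements of any degree. By \cite{EGSV}, there is a uniformly $H(\dv)$-bounded projection onto the Raviart-Thomas space whose value on $K$ depends only on its argument on $\omega_\T(\{K\})$. Together with the Scott-Zhang operator, it gives Assumption \ref{as1}. The indicator \eqref{eta} is the built-in least-squares functional, and \eqref{main} again holds without oscillation.

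\subsection{Example 4: The steady Navier-Stokes equations}

Let $d\in\{2,3\}$ and $X=H^1_0(\Omega)^d\times L^2(\Omega)$, with $\|(v,p)\|_X^2=\|\nabla v\|^2+\|p\|^2$ and $(v,p)^\circ=v$. Use Taylor-Hood elements of velocity degree $k\ge2$, and let $k'=2k$. Assumption \ref{as1} holds if the pressure is interpolated by the $L^2$-bounded variant of the Scott-Zhang operator, which averages over elements.

Fix a discrete velocity $\bar u$ on $\T_0$, such as a coarse ensemble mean. Write $p_\Omega$ for the mean of $p$ and let
$$\langle B(v,p),(w,\pi)\rangle=(\nu\nabla v-p\,{\rm Id}-\bar u\otimes v-v\otimes\bar u,\nabla w)-(\dv v+p_\Omega,\pi).$$
Assume that $B$ satisfies the inf-sup conditions of Assumption \ref{as2}. Assume also that the exact velocity lies within distance $\varrho=c_b/(4C_4^2)$ of $\bar u$ in $H^1_0$, where $C_4$ is the norm of the embedding $H^1_0\subset L^4$. For uniformly stable Taylor-Hood pairs, this covers small data with $\bar u=0$. By the usual compact perturbation argument \cite[Chapter IV]{GR}, it also covers a nonsingular solution at any Reynolds number, provided $\T_0$ is fine enough and $\bar u$ is close enough to that solution.

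Let $v'$ be the projection of $v-\bar u$ onto the ball of radius $\varrho$ in $H^1_0(\Omega)^d$. Set $D(w,\pi)=-\pi$, $r(v,p)=\dv v+p_\Omega$, and
$$g(v,p)=\nu\nabla v-p\,{\rm Id}-\bar u\otimes v-v\otimes\bar u+\bar u\otimes\bar u-v'\otimes v'.$$
At the exact solution $v'=v-\bar u$, so $g=\nu\nabla v-p\,{\rm Id}-v\otimes v$ and \eqref{pde} holds. The only nonconstant part of $\Phi$ comes from $v'\otimes v'$. As a map into $L^2$, this term has Lipschitz constant at most $2C_4^2\varrho=c_b/2$. Hence $q=1/2$. Omitting all tensor products gives the Stokes problem, with $q=0$ and no restriction on the data.

\section{Concluding remarks}

A shared linear operator, an explicit fluctuation, and accumulated indicators together give an adaptive method that is instance optimal without coarsening. The proof does not depend on the dimension, and it needs neither an energy nor a reduction property of the estimator.

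The results concern the marking rule introduced here. They do not decide whether the maximum strategy of \cite{DKS} is instance optimal in three dimensions, or whether D\"orfler marking with the built-in least-squares estimator gives optimal rates. The parameter $\lambda$ has to be small, as the bulk parameter has to be in the theory of optimal rates. We have assumed exact integration and exact linear solves. The constants have not been optimized, and the method has not been tested numerically.

\appendix

\section{Proof of Lemmas \ref{lm:est} and \ref{lm:loc}}\label{app:est}

We use two standard estimates \cite{V}. For a piecewise polynomial field $P$ of degree $k'$ on $\T$, inverse inequalities give
\begin{equation}\label{inv}
\sum_{K\in\T}\big(h_K^2\|\dv P\|_K^2+h_K\|[P\mathbf n]\|_{\partial K\cap\Omega}^2\big)\le C\|P\|^2.
\end{equation}
Since $-\dv g(u)=f$, testing with bubble functions gives
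\begin{equation}\label{bub}
\begin{aligned}
\sum_{K\in\T}&\big(h_K^2\|f+\dv P\|_K^2+h_K\|[P\mathbf n]\|_{\partial K\cap\Omega}^2\big)\\
&\le C\|g(u)-P\|^2+C\sum_{K\in\T}h_K^2\|f-Q_\T f\|_K^2.
\end{aligned}
\end{equation}

\emph{Proof of \eqref{mono}.} By \eqref{inv} and the Lipschitz continuity of $g$ and $r$, on every mesh
\begin{equation}\label{lip}
|\eta_\T(w)-\eta_\T(v)|\le C\|v-w\|_X\qquad\forall v,w\in X.
\end{equation}
For the first inequality it therefore suffices to show $\eta_{\T'}(v)\le C\eta_\T(v)$. In the first two terms of \eqref{eta} on $\T'$, write $g_{\T'}=g_\T+(g_{\T'}-g_\T)$. The contribution of $f$ and $g_\T$ is no larger than on $\T$, because the weights decrease and $g_\T$ has no new jumps. By \eqref{inv}, the remainder contributes at most $C\|g_{\T'}-g_\T\|\le C\|g(v)-g_\T\|$. The third term does not increase and the fourth is unchanged. The second inequality follows from $S_\T=G_\T S_{\T'}$ and \eqref{proj}.

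\emph{Proof of \eqref{rel}.} The first inequality follows from \eqref{stab} and $\A u=0$. For the second, let $w\in X$, and let $\M\subset\T$ be such that $z=w-\Pi_\T w$ vanishes on all elements outside $\M$. Integrating by parts on each element gives
\begin{align*}
\langle\A v,z\rangle={}&(g(v)-g_\T,\nabla z^\circ)+(r(v),Dz)\\
&-\sum_K\int_K(f+\dv g_\T)\cdot z^\circ+\sum_e\int_e[g_\T\mathbf n]\cdot z^\circ,
\end{align*}
where $e$ runs over the interior faces. Only elements of $\M$ and their faces contribute. We estimate these terms with \eqref{sz} and add $\langle\A v,\Pi_\T w\rangle=\langle BS_\T\A v,\Pi_\T w\rangle$. This yields
\begin{equation}\label{res}
|\langle\A v,w\rangle|\le C\big(\zeta_\T(v)+\eta_\T(\M,v)\big)\|w\|_X.
\end{equation}
Taking $\M=\T$ and using \eqref{stab} gives the bound for $\|u-v\|_X$. Since $Q_\T$ is the best approximation on each element and $\dv g_\T$ has degree at most $k'$,
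\begin{equation}\label{oscK}
\osc_\T(K)\le\eta_\T(K,v)+\|g(u)-g(v)\|_K.
\end{equation}
Summing the squares gives the bound for $\osc_\T$.

\emph{Proof of \eqref{loc}.} Put $\mathcal R=\T\cap I(\T_*)$ and $\T'=\T\oplus\T_*$, so that $\mathcal R=\T\setminus\T'$. Let $v_*$ be the best approximation of $u$ in $X_{\T_*}$. Both $v$ and $v_*$ lie in $Y=X_{\T'}$. By \eqref{local}, the estimate \eqref{res} holds for all $w\in Y$ with $\M=\omega_\T(\mathcal R)$. Hence \eqref{stab} gives
\begin{align*}
(1-q)c_b\|v-v_*\|_X&\le\|\A v\|_{Y'}+\|\A v_*\|_{X'}\\
&\le C\big(\zeta_\T(v)+\eta_\T(\omega_\T(\mathcal R),v)+E(\T_*)\big).
\end{align*}
By the triangle inequality, $\|u-v\|_X$ obeys a bound of the same form.

Next, \eqref{bub} with $P=Q_\T g(u)$ and $r(u)=0$ give $\eta_\T(u)\le C\osc_\T$. Thus, by \eqref{lip},
$$\eta_\T(v)\le C\big(\|u-v\|_X+\osc_\T\big).$$
Each element of $\T\setminus\mathcal R$ is contained in an element of $\T_*$. These elements therefore contribute at most $\osc_{\T_*}^2$ to $\osc_\T^2$. Using \eqref{oscK} on $\mathcal R$, we obtain
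$$\osc_\T\le\osc_{\T_*}+\eta_\T(\mathcal R,v)+C\|u-v\|_X.$$
The last two estimates and the bound for $\|u-v\|_X$ prove \eqref{loc}.

\section{Proof of Lemma \ref{lm:ens}}\label{app:ens}

In this appendix all norms, inner products, and adjoints are those of $X$. Write $S_i$ and $G_i$ for the operators on $\T^i$. Since $S_iBv_0=v_0$, every $v\in X$ satisfies
\begin{equation}\label{ball}
\|S_i\Phi(v)-v_0\|\le\|S_i(\Phi(v)-\Phi(v_0))\|+\|S_i\A v_0\|\le q\|v-v_0\|+(1-q)R.
\end{equation}
Here we used \eqref{stab} to get $\|S_i\A v_0\|\le2\Gamma\|u-v_0\|$. So each $S_i\Phi$ maps the closed ball of radius $R$ about $v_0$ into itself. This proves the first assertion.

\emph{Step 1: a linear estimate.} Let $m=2^p$ and $\vartheta=(1-1/(4\Gamma^2))^{1/2}<1$. Given indices $a_1\le b_1\le a_2\le\cdots\le a_m\le b_m$, put $P_j=G_{b_j}-G_{a_j}$. We claim that
\begin{equation}\label{lin}
\frac1m\sum_{j=1}^m\|P_jx\|^2\le4\Gamma^2\vartheta^p\|x\|^2\qquad\forall x\in X.
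\end{equation}
This is a version of the quasi-orthogonality in \cite{F22}. The short proof follows the classical argument for bases in uniformly convex spaces \cite{J}.

If $G_i^*y=y$ and $G_i^*y'=0$, then $\|y\|\le\Gamma\|y-y'\|$. The parallelogram law gives
$$\|y+y'\|^2\le(2-\Gamma^{-2})\|y\|^2+2\|y'\|^2\le4\vartheta^2\max(\|y\|,\|y'\|)^2.$$
Choose $e_j$ with $\|e_j\|\le1$ and $(P_jx,e_j)=\|P_jx\|$. Put $y_j=P_j^*e_j$, so that $\|y_j\|\le2\Gamma$. By \eqref{proj}, $G_{b_l}^*$ fixes $y_j$ for $j\le l$ and annihilates it for $j>l$. The last inequality therefore applies to the sums of the $y_j$ over any two adjacent ranges of indices. Dyadic induction gives $\|\sum_jy_j\|\le2\Gamma(2\vartheta)^p$, and hence
$$\sum_j\|P_jx\|=\Big(x,\sum_jy_j\Big)\le2\Gamma m\vartheta^p\|x\|.$$
Together with $\|P_jx\|\le2\Gamma\|x\|$, this proves \eqref{lin}.

\emph{Step 2: freezing the fluctuation at the ensemble mean.} Fix an integer $\ell_*\ge1$ and let $L=2m^{\ell_*}$. For $0\le\ell\le\ell_*$, cut $\{\ell,\ldots,\ell+L-1\}$ into $m^\ell$ consecutive blocks of equal length, called the blocks of level $\ell$. Let $\langle v\rangle_{\mathcal I}$ be the mean of the $v_i$ over a block $\mathcal I$, and put
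$$V_\ell^2=\frac1L\sum_{\mathcal I\text{ of level }\ell}\ \sum_{i\in\mathcal I}\|v_i-\langle v\rangle_{\mathcal I}\|^2.$$
Replacing the means by any other vectors, one for each block, cannot decrease this sum. In particular, $V_0\le R$.

Let $\mathcal I$ be a block of level $\ell<\ell_*$. For $i\in\mathcal I$, put $w_i=S_i\Phi(\langle v\rangle_{\mathcal I})$. Then
\begin{equation}\label{fluct}
\|v_{i+1}-w_i\|\le q\|v_i-\langle v\rangle_{\mathcal I}\|.
\end{equation}
All the $w_i$ are Galerkin approximations of one linear problem. Thus $w_i=v_0+G_ix$ with $x=w_{\max\mathcal I}-v_0$. The mean lies in the ball of radius $R$ about $v_0$, so $\|x\|\le R$ by \eqref{ball}.

Cut $\mathcal I$ into $m$ consecutive parts $\mathcal I_1,\ldots,\mathcal I_m$ of equal length. Let $a_j=\min\mathcal I_j$, and let $b_j$ maximize $\|w_i-w_{a_j}\|$ over $i\in\mathcal I_j$. By \eqref{lin},
\begin{equation}\label{meanpart}
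\frac1{\#\mathcal I}\sum_{j=1}^m\sum_{i\in\mathcal I_j}\|w_i-w_{a_j}\|^2\le\frac1m\sum_{j=1}^m\|P_jx\|^2\le4\Gamma^2\vartheta^pR^2.
\end{equation}
As $\mathcal I$ and $j$ vary, the shifted sets $\mathcal I_j+1$ are exactly the blocks of level $\ell+1$. Replace the mean over $\mathcal I_j+1$ by $w_{a_j}$. Then \eqref{fluct}, \eqref{meanpart}, and the triangle inequality give
$$V_{\ell+1}\le qV_\ell+2\Gamma\vartheta^{p/2}R,\qquad\text{so}\qquad V_{\ell_*}\le\Big(q^{\ell_*}+\frac{2\Gamma\vartheta^{p/2}}{1-q}\Big)R.$$
Choose $p$ and $\ell_*$ so that the bracket is at most $\delta/2$. The blocks of level $\ell_*$ are pairs $\{i,i+1\}$, and $4V_{\ell_*}^2$ is the average of $\|v_{i+1}-v_i\|^2$ over these pairs. One pair therefore has $\|v_{i+1}-v_i\|\le\delta R$. The lemma follows with $M=\ell_*+L$.

\section{Proof of Theorem \ref{th:stab}}\label{app:stab}

Let $v_0=u^j$, and let $v_1,v_2,\ldots$ be the results of the successive update steps from step $j$ on. Lemma \ref{lm:ens} applies to this sequence and to each of its tails. At an update step we have $\eta\le\zeta/\lambda$, so \eqref{rel} gives
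$$\|u-v_i\|_X\le C_\lambda\|v_{i+1}-v_i\|_X,\qquad C_\lambda=C_0(1+1/\lambda).$$
The first assertion of the lemma gives $\|u-v_l\|_X\le(1+C_1)\|u-v_i\|_X$ for $l\ge i$. Take $\delta=1/(2C_\lambda C_1(1+C_1))$. If there are at least $M$ updates, then for the index $i<M$ supplied by the lemma,
$$\|u-v_M\|_X\le(1+C_1)C_\lambda\|v_{i+1}-v_i\|_X\le\tfrac12\|u-v_0\|_X.$$
Repeating this argument and using \eqref{rel}, we obtain with $\kappa=2^{-1/M}$
\begin{equation}\label{errdecay}
\zeta_n\le C_0\|u-u^n\|_X\le C\kappa^{U(j,n)}\|u-u^j\|_X\le C\kappa^{U(j,n)}\xi_j.
\end{equation}

It remains to bound $\eta_n$. If $U(j,n)=0$, then $\eta_n\le C_0\eta_j$ by \eqref{mono}. Otherwise let $i<n$ be the last update step, so that $u^n=u^{i+1}$ and $U(j,i)=U(j,n)-1$. By \eqref{mono} and \eqref{errdecay},
$$\eta_n\le C_0(\eta_i+\zeta_i)\le C_\lambda\zeta_i\le C\kappa^{U(j,n)-1}\xi_j.$$
This proves \eqref{decay}.

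\section{Proof of Theorem \ref{th:io}}\label{app:io}

Choose $\T_*$ with $|\T_*|\le N$ and $E(\T_*)=\sigma_N$. Suppose that $\xi_n>C_*\sigma_N$. We show that $t_n\le5N/\theta$.

At a refinement step $j\le n$ we have $\xi_j\le(1+\lambda)\eta_j\le\frac54\eta_j$. Also $\xi_n\le C_2\xi_j$ by \eqref{decay}. Hence
\begin{equation}\label{large}
\eta_j>4C_0^2\sigma_N\qquad\text{at every refinement step }j\le n.
\end{equation}
Call a refinement step $j<n$ \emph{certified} if step $j+1$ is also a refinement step. Write $t_n=t^++t^-$, where $t^+$ is the time spent in certified steps.

\emph{Step 1: the certified time.} Let $j$ be certified and $v=u^j=u^{j+1}$. Let $\T$ be any mesh that occurs during the call of ${\tt grow}$ in step $j$, so that $\T_j\le\T\le\T_{j+1}$. By \eqref{mono} and \eqref{large},
$$\zeta_\T(v)\le C_0\zeta_{j+1}<C_0\lambda\eta_{j+1}\le C_0^2\lambda\,\eta_\T(v),\qquad\eta_\T(v)\ge\frac{\eta_{j+1}}{C_0}>4C_0\sigma_N.$$
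Since $\lambda\le\lambda_*$, the first and third terms on the right of \eqref{loc} each contribute at most $\eta_\T(v)/4$. Therefore
$$\sum_{K\in\T\cap I(\T_*)}\mu_\T(K,v)\ge\frac{\eta_\T\big(\omega_\T(\T\cap I(\T_*)),v\big)^2}{C_\omega\,\eta_\T(v)^2}\ge\frac1{4C_0^2C_\omega}=\theta.$$
So throughout every certified step, the clocks of the simplices in the fixed set $I(\T_*)$ advance at a combined speed of at least $\theta$. A clock is never reset and never passes $1$, and a bisected simplex never returns to the mesh. Hence
$$\theta t^+\le\#I(\T_*)\le N.$$

\emph{Step 2: the remaining time.} A refinement step $j$ increases $\Delta$ by $\Delta_j$. If it is not certified, the update step that follows decreases $\Delta$ by $\frac34\Delta_{j+1}=\frac32\Delta_j$. All other update steps also decrease $\Delta$. Let $n'=n+1$ if step $n$ is an update step, and $n'=n$ otherwise. Summing the changes of $\Delta$ over the steps before $n'$ gives
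$$0<\Delta_{n'}\le1+t^++t^--\tfrac32t^-.$$
Thus $t^-\le2+2t^+$, and $t_n\le2+3N/\theta\le5N/\theta$.

This proves \eqref{time}. If $|\T_n|\ge\Lambda N$, then $t_n\ge6N/\theta$ by \eqref{count}. Now \eqref{main} follows from \eqref{time} and \eqref{rel}.

\section{Proof of Theorem \ref{th:cost}}\label{app:cost}

The rule for $\Delta_n$ gives
\begin{equation}\label{Delta}
\Delta_n=2^{\,n-j-3U(j,n)}\Delta_j\qquad\text{for }j\le n.
\end{equation}
Let $n$ be any index with $\xi_n>\varepsilon$. Then $t_n\le5N/\theta$ by \eqref{time}, and $U(0,n)\le C(1+\log(\xi_0/\varepsilon))$ by \eqref{decay}. By \eqref{Delta} and \eqref{count},
$$n=3U(0,n)+\log_2\Delta_n\le C\big(1+\log(\xi_0/\varepsilon)+\log N\big).$$
So $n_\varepsilon$ exists and satisfies the stated bound. From now on let $n=n_\varepsilon-1$. Then $t_{n+1}\le t_n+\Delta_n\le2t_n+1\le11N/\theta$, and \eqref{count} completes the proof of \eqref{steps}.

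For \eqref{work}, constants may depend on $s$. Put $A=A_s+\xi_0$ and $Z=(A/\varepsilon)^{1/s}\ge1$. For $j\le n$, let $N_j$ be the least positive integer with $C_*A_sN_j^{-s}<\xi_j$. Then $t_j\le5N_j/\theta$ by \eqref{time}. Since $\xi_j\le C_2\xi_0$, it follows that
$$\Delta_j\le1+t_j\le C(A/\xi_j)^{1/s}.$$
In particular, $\Delta_n\le CZ$. Write $U=U(j,n)$. The inequality $\varepsilon<\xi_n\le C_2\kappa^U\xi_j$ and the identity \eqref{Delta} give, respectively,
$$\Delta_j\le CZ\kappa^{U/s},\qquad\Delta_j\le CZ\,2^{3U-(n-j)}.$$
Use the first bound if $U\ge(n-j)/4$ and the second otherwise. In both cases,
$$\Delta_j\le CZ\rho^{\,n-j},\qquad\rho=\max\big(\kappa^{1/(4s)},2^{-1/4}\big)<1.$$
For $j=0$ this reads $\rho^{-n}\le CZ$, which implies $n+2\le CZ$. Finally, by \eqref{count},
$$\sum_{i=0}^{n+1}\#\T_i\le(n+2)\#\T_0+C_{\rm cl}\sum_{j=0}^n(n+1-j)\Delta_j\le CZ,$$
which is \eqref{work}.

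\end{document}
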